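\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{fact}{Fact}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}

\title{Universality and Common Limits of Circle Maps\\ with Real Critical Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the scalings of a critical circle homeomorphism are universal for every real critical exponent $\ell>1$ and every irrational rotation number. For large $\ell$ the same holds for maps with a flat interval, and hence for Fibonacci coverings. It follows that the common limit of Fibonacci homeomorphisms and coverings, found by Levin and \'Swi\c{a}tek along odd integer exponents, is the limit along all real exponents. The proof uses a M\"obius invariant energy which decreases under conjugation by a power map.
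\end{abstract}

\section{Introduction}
\subsection{Renormalization and the critical exponent.}
Levin and \'Swi\c{a}tek~\cite{LS} showed that the renormalization fixed points of golden mean circle homeomorphisms and of Fibonacci coverings have the same limit as the critical exponent $\ell$ grows. In their theorem, and in its sequel~\cite{LSd}, $\ell$ is an odd integer. The restriction comes from the theory of renormalization for a fixed exponent, which needs maps that are holomorphic at the critical point. See~\cite{dF,dFdM,Ya,GMdM} for homeomorphisms and~\cite{LSu} for coverings.

Universality has long been expected for all real exponents. For homeomorphisms it is known that fixed points exist~\cite{EE,Ep} and that conjugacies are quasisymmetric~\cite{EdF}; see~\cite{Pa} for quasisymmetry in the presence of a flat interval. To our knowledge, the strongest result on convergence is due to Gorbovickis and Yampolsky~\cite{GY}. It concerns analytic homeomorphisms of bounded type whose exponent is sufficiently close to an odd integer.

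In this paper we prove universality by a real method in which the arithmetic of $\ell$ plays no role. We then remove the restriction on $\ell$ from the main theorem of~\cite{LS}.

\subsection{Statement of the results.}
\paragraph{Outline of the work.}
We define a non-negative energy of a circle diffeomorphism and show that it drops when the diffeomorphism is conjugated by a power map. The drop measures the deviation from linearity at the fixed point of the power map, summed over all scales. Given two circle maps, we close up their critical orbits and iterate the pull-back of a diffeomorphism which matches these orbits. The smooth parts of the maps return only a bounded amount of energy per step, so the average drop is bounded. This forces the conjugacy to be asymptotically linear.

The pull-back is Thurston's. It was recently applied to real exponents, for a different purpose, in~\cite{BR}. Our energy is a symmetrized relative entropy of the Liouville currents of~\cite{Bo}. It is modeled on the Weil--Petersson metric, and related functionals appear in~\cite{TT,LTW}. The passage to $\ell=\infty$ follows the scheme of~\cite{LS} and relies on the uniqueness theorem proved there.

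\paragraph{The classes of maps.}
Let $\TT=\RR/\pi\mathbb{Z}$. For real $\ell>1$ put $p(x)=\mathrm{sgn}(x)|x|^\ell$.

\begin{defi}
Let $f$ be a continuous, weakly order preserving map of $\TT$ of degree one, with irrational rotation number. Suppose that $U=f^{-1}(0)=[a,b]$ is an arc or a point and that $f:\TT\setminus U\to\TT\setminus\{0\}$ is a $C^3$ diffeomorphism. Suppose also that $f=p\circ\xi_-$ just to the left of $a$ and $f=p\circ\xi_+$ just to the right of $b$, where $\xi_-,\xi_+$ are $C^3$ diffeomorphisms defined on two-sided neighborhoods of $a$ and $b$. We write $f\in\cC_\ell$ if $a=b$ and $\xi_-=\xi_+$. We write $f\in\cF_\ell$ if $a\neq b$.
\end{defi}

Up to a $C^3$ change of coordinates, $\cC_\ell$ is the usual class of critical circle homeomorphisms with exponent $\ell$.

\paragraph{Fibonacci coverings.}
In~\cite{LS} a covering is represented by a box mapping with two increasing branches, each with one critical point and critical value $0$. This makes sense for real $\ell$. For Fibonacci combinatorics, the orbit of $0$ is ordered as under the golden mean rotation and stays in the interval $I$ between the two critical points (\cite{LS}, Section 8).

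Embed $I$ in a circle and let $U$ be the complementary arc. Keep the map on the two subintervals of $I$ which it sends into $I$. Extend it so that the interval between them is mapped diffeomorphically onto $U$, and send $U$ to $0$. The result belongs to $\cF_\ell$, and it has the same orbit of $0$ and the same renormalized branches. Thus our statements about $\cF_\ell$ apply to Fibonacci coverings.

\paragraph{Renormalization.}
Let $q_n$ be the closest return times of $f$. Let $F_n$ be the lift of $f^{q_n}$ for which $d_n=F_n(0)$ is closest to $0$. Put
\[ \tau_n=d_{n-1}/d_n<0,\qquad \phi_n(x)=F_n(d_nx)/d_n , \]
and let $x_n$ be the largest zero of $\phi_n$. As in~\cite{LS}, for the golden mean rotation number $\cR^n(f)$ denotes the rescaled first return map to $(x_n,\tau_nx_{n-1})$. Its two branches are $\phi_n(x)$ and $\tau_n\phi_{n-1}(x/\tau_n)$. The fixed point equation is
\begin{equation}\label{fix}
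\phi=\tau^2\,\phi\circ G,\qquad G(x)=\tau^{-1}\phi(x/\tau).
\end{equation}

\paragraph{The main theorem and the results behind it.}

\begin{theo}\label{main}
There exist $x_0<0$ and $\tau<-1$ with the following property. For every real $\ell>1$ choose $f_\ell\in\cC_\ell\cup\cF_\ell$ with the golden mean rotation number. Then there are $k_\ell$ such that, whenever $n_\ell\geq k_\ell$, the maps $\cR^{n_\ell}(f_\ell)$ converge almost uniformly on $(x_0,x_0/\tau)\cup(x_0/\tau,\tau x_0)$ as $\ell\to\infty$ through the real numbers. The limit does not depend on the choices. It is the circle homeomorphism of the class $\mathcal{EWF}$ of~\cite{LS}.
\end{theo}

Theorem 1 of~\cite{LS} is the case of odd integers. In the next two theorems $\ell_0$ is an absolute constant, and a \emph{class} means either $\cC_\ell$ with $\ell>1$ or $\cF_\ell$ with $\ell\geq\ell_0$.

\begin{theo}\label{fixed}
For each class there are $\tau_*<-1$, $x_*<0$ and a solution $\phi_*$ of~\eqref{fix} on $[x_*,\tau_*x_*)$, with $\tau=\tau_*$, such that the following holds. For every map of the class with the golden mean rotation number, $\tau_n\to\tau_*$, $x_n\to x_*$, and $\phi_n\to\phi_*$ almost uniformly on $[x_*,\tau_*x_*)$.
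\end{theo}

\begin{theo}\label{rigid}
Let $f,g$ belong to one class and have the same irrational rotation number. Define $H$ on the orbit of $0$ by $H(f^j(0))=g^j(0)$. Then
\[ \frac{H(x')}{H(x)}-\frac{x'}{x}\longrightarrow 0 \]
as $x,x'$ tend to $0$ within this orbit with $x'/x$ bounded.
\end{theo}

\begin{coro}\label{univ}
Let $\ell>1$ be real and let $f,g\in\cC_\ell$ have the same irrational rotation number. Then $\tau_n(f)-\tau_n(g)\to0$, and $\phi_n^f-\phi_n^g\to0$ uniformly on $[\tau_n(f),0]\cap[\tau_n(g),0]$.
\end{coro}

We do not obtain a rate of convergence. For the exponents they treat, the works quoted above give an exponential rate and smooth conjugacies. We also do not compute $\ell_0$. The natural range for $\cF_\ell$ would be $\ell>2$, since the geometry degenerates for $\ell\leq2$ by~\cite{GJSTV}.

\subsection{The limit class $\mathcal{EWF}$.}
We use Definition 1.4 and Theorem 3 of~\cite{LS} in the following form.

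\begin{fact}\label{ewf}
Apart from the choice of $R$, only one triple $(\phi,x_0,\tau)$ satisfies these conditions.
\begin{enumerate}
\item $x_0<0$, $\tau<-1$ and $x_0/\tau<1<\tau x_0<R<\tau^2$. The map $\phi$ is an increasing analytic diffeomorphism of an interval $(x_0,R')$ onto $(0,R)$. It satisfies $\phi(0)=1$, $\phi(x_0/\tau)=\tau x_0$ and $\phi(x_0/\tau^2)=x_0/\tau$.
\item Equation~\eqref{fix} holds on $[x_0,x_0/\tau]$. The circle homeomorphism given by $\phi$ on $[x_0,x_0/\tau]$ and by $\tau\phi(x/\tau)$ on $[x_0/\tau,\tau x_0]$ has the golden mean rotation number.
\item $\phi$ extends to a holomorphic unbranched covering of $\{0<|z|<R\}$ by a real-symmetric topological disk with real trace $(x_0,R')$. The preimage of $\{0<|z|<r\}$ lies in the disk with diameter $(x_0,\phi^{-1}(r))$. The real inverse branch maps Poincar\'e neighborhoods of intervals into Poincar\'e neighborhoods with the same angle.
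\item $G(x)=x-\epsilon(x-x_0)^3+O(|x-x_0|^4)$ with $\epsilon>0$.
\end{enumerate}
\end{fact}

Throughout, $c$ and $C$ are positive constants which may change from line to line.

\section{Energy of circle diffeomorphisms}
\subsection{Basic properties.}
Call a diffeomorphism $h$ of $\TT$ \emph{regular} if it preserves orientation and $h''$ is H\"older continuous. We write $y=h(x)$. For two points of the graph we write $\Delta x=x_1-x_2$, $\Delta y=y_1-y_2$, and likewise for other coordinates. Put
\[ \Upsilon_h=\log\frac{\sin\Delta y}{\sin\Delta x},\qquad
\cJ(h)=\iint_{\TT^2}\partial_1\Upsilon_h\,\partial_2\Upsilon_h\,dx_1dx_2 . \]
The function $\Upsilon_h$ is $C^1$, and its mixed derivative is $O(|\Delta x|^{\nu-1})$ for some $\nu>0$. The integral may be computed in any parametrization of the graph. It does not change if $u(x_1)+u(x_2)$ is added to $\Upsilon_h$, where $u\in C^1(\TT)$. Integration by parts gives
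\begin{equation}\label{parts}
\cJ(h)=\iint\bigl(\Upsilon_h+u(x_1)+u(x_2)\bigr)
\left(\frac{dx_1dx_2}{\sin^2\Delta x}-\frac{dy_1dy_2}{\sin^2\Delta y}\right).
\end{equation}
For $u=-\frac12\log h'$ the integrand has the form $\frac12(A-B)\log(A/B)$. Hence $\cJ(h)\geq0$.

We need to localize the energy. Let $\cJ_\chi(h)$ be the integral defining $\cJ(h)$ with the factor $\chi(x_1)$ inserted. For an arc $A$ put
\[ \Lambda_A(h)=\iint_{A\times A}\log\frac1{|\sin\Delta y|}\,dx_1dx_2,\qquad
\cE_A(h)=1+\Lambda_A(h)+\Lambda_{h(A)}(h^{-1}). \]
The subscript is omitted when $A=\TT$.

\begin{lem}\label{local}
Let $h,\tilde h$ be regular. Let $\chi$ be a $C^1$ function with compact support in an open arc $A$.

(a) Suppose that $\tilde h\circ\psi_1=\psi_2\circ h$ on $A$, where $\psi_1,\psi_2$ are orientation preserving $C^3$ diffeomorphisms of $\TT$. Then
$|\cJ_\chi(h)-\cJ_{\chi\circ\psi_1^{-1}}(\tilde h)|\leq C\cE_A(h)$.

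(b) If $\log h'$ is bounded in $C^1(A)$, then $|\cJ_\chi(h)|\leq C$.

The constants depend only on $A$, $\chi$, and the $C^3$ norms of $\psi_i^{\pm1}$ in (a) or the assumed bound in (b).
\end{lem}
\begin{proof}
Take a cut-off function $\chi_1$ supported in $A$ and equal to $1$ on an arc which contains the support of $\chi$ in its interior. First consider the part of the integral with weight $\chi(x_1)(1-\chi_1(x_2))$. There $|\partial_i\Upsilon_h|dx_i\leq C\,dx_i+dy_i/|\sin\Delta y|$. The two points are separated by two fixed subarcs of $A$. If $\delta$ is the length of the shorter of their images, this part is at most $C(1+\log^+(1/\delta))\leq C\cE_A(h)$. The same bound holds for $\tilde h$. Part (b) follows, because the remaining integrand is then bounded.

For (a) it remains to treat the weight $\chi(x_1)\chi_1(x_2)$. On $A\times A$, the pull-back of $\Upsilon_{\tilde h}$ equals $\Upsilon_h+\Theta$, where
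$\Theta=\Upsilon_{\psi_2}(y_1,y_2)-\Upsilon_{\psi_1}(x_1,x_2)$. Put $d\mu=dx+dy$. Since the $\Upsilon_{\psi_i}$ are $C^2$, we have $|\partial_i\Theta|dx_i\leq Cd\mu_i$ and $|\partial_1\partial_2\Theta|dx_1dx_2\leq Cd\mu_1d\mu_2$. Integrate the two cross terms by parts, so that $\Upsilon_h$ is not differentiated. The difference of the integrals is then at most
\[ C\iint_{A\times A}\Bigl(1+\log\frac1{|\sin\Delta x|}+\log\frac1{|\sin\Delta y|}\Bigr)d\mu_1d\mu_2 . \]
When this is expanded, every term other than $\Lambda_A(h)$ and $\Lambda_{h(A)}(h^{-1})$ is bounded.
\end{proof}

\subsection{Conjugation by a power map.}
Identify $\RR\cup\{\infty\}$ with $\TT$ by the tangent. Let $h$ be regular and fix $0$ and $\infty$. The substitution $x=\pm e^{2s}$, $y=\pm e^{2\eta}$ turns its graph into two increasing curves $\gamma_\pm$ in the $(s,\eta)$-plane. We write such a curve as
\[ s=r-Z(r),\qquad \eta=r+Z(r),\qquad |Z'|<1 . \]
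Thus $4Z=\log(y/x)$, and both $Z_\pm'$ and $Z_+-Z_-$ are $O(e^{-2|r|})$.

Put $t=1/\ell$. The map $p^{-1}\circ h\circ p$ has the curves $t\gamma_\pm$. It is regular, because its derivative is the composition of $h'(x)(h(x)/x)^{t-1}$ with $p$, and similarly at $\infty$.

Let $L_t(\sigma)=t^2/\sinh^2t\sigma$ and $M_t(\sigma)=t^2/\cosh^2t\sigma$. Define
\begin{gather*}
k_t(\sigma,u)=L_t(\sigma)\log\frac{\sinh tu}{\sinh t\sigma}+M_t(\sigma)\log\frac{\cosh tu}{\cosh t\sigma},\\
\cK_t(\gamma)=\iint_{\gamma\times\gamma}\bigl[k_t(\Delta s,\Delta\eta)\,ds_1ds_2+k_t(\Delta\eta,\Delta s)\,d\eta_1d\eta_2\bigr],\\
\cQ_t(\gamma_+,\gamma_-)=\int_{\RR^2}S\cdot\bigl((M_t\otimes M_t)*S\bigr)\,ds\,d\eta .
\end{gather*}
Here $S$ is the indicator of the region below $\gamma_+$ minus the indicator of the region below $\gamma_-$. Note that $\cK_t(\gamma)=\cK_1(t\gamma)$, and that $\cQ_t$ scales in the same way.

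\begin{lem}\label{split}
$\cJ(h)=\cK_1(\gamma_+)+\cK_1(\gamma_-)+2\cQ_1(\gamma_+,\gamma_-)$.
\end{lem}
\begin{proof}
Up to a term $u(x_1)+u(x_2)$, the function $\Upsilon_h$ equals
\begin{equation}\label{ups}
\Upsilon^+=\log\frac{\sinh\Delta\eta}{\sinh\Delta s}\qquad\mbox{or}\qquad
\Upsilon^-=\log\frac{\cosh\Delta\eta}{\cosh\Delta s},
\end{equation}
according as the two points lie on the same curve or on different curves. The first measure in~\eqref{parts} becomes $L_1(\Delta s)ds_1ds_2$ or $M_1(\Delta s)ds_1ds_2$, respectively. The second measure has the same form in $\eta$.

Write $\gamma_\pm$ as graphs $\eta=\eta_\pm(s)$. Then $\cJ(h)-\cK_1(\gamma_+)-\cK_1(\gamma_-)$ is the sum of
\[ -\iint M_1(s_1-s_2)\sum_{i,j=\pm}ij\,\log\cosh\bigl(\eta_i(s_1)-\eta_j(s_2)\bigr)\,ds_1ds_2 \]
and the same expression with the roles of $s$ and $\eta$ exchanged. Since $(\log\cosh)''=M_1$, the inner sum equals
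\[ -\int_{\eta_-(s_1)}^{\eta_+(s_1)}\int_{\eta_-(s_2)}^{\eta_+(s_2)}M_1(u_1-u_2)\,du_2du_1 . \]
So each of the two expressions equals $\cQ_1(\gamma_+,\gamma_-)$.
\end{proof}

We measure the deviation of a curve from slope one by
\[ \cN(\gamma)=\iint_{|\Delta r|\leq1}\Bigl[\Psi\Bigl(\frac{\Delta\eta}{\Delta s}\Bigr)ds_1ds_2+\Psi\Bigl(\frac{\Delta s}{\Delta\eta}\Bigr)d\eta_1d\eta_2\Bigr], \]
where $\Psi(z)=z-1-\log z\geq0$. The following proposition is the key to the paper.

\begin{prop}\label{drop}
If $0<t\leq t_0<1$, then
\[ \cK_1(\gamma)-\cK_t(\gamma)\geq c\,\cN(\gamma)\qquad\mbox{and}\qquad 0\leq\cQ_t\leq t^2\cQ_1, \]
where $c$ depends only on $t_0$.
\end{prop}
\begin{proof}
The Fourier transform of $M_t$ is $\hat M_t(\zeta)=\pi\zeta/\sinh(\pi\zeta/2t)$. Hence $0<\hat M_t\leq t\hat M_1$, and Plancherel's formula gives the second claim.

For the first claim, expand $\Phi=k_1-k_t$ in the variable $u$ about $u=\sigma$. We have
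\[ \Phi(\sigma,\sigma)=0,\qquad \partial_u\Phi(\sigma,\sigma)=-\tfrac12m'(\sigma),\qquad m=L_1+M_1-L_t-M_t . \]
The function $m$ is smooth and decays exponentially. Its integral is zero, because its primitive $(\tanh-\coth)(\sigma)-t(\tanh-\coth)(t\sigma)$ vanishes at $\pm\infty$. The function $e(s)=\eta(s)-s$ has an integrable derivative. So the linear term of the expansion is absolutely integrable, and its integral is
\[ -\frac12\iint m'(\sigma)\bigl(e(s+\sigma)-e(s)\bigr)ds\,d\sigma
=\frac{e(\infty)-e(-\infty)}2\int m=0 . \]

Next,
\[ -\partial_u^2k_t(\sigma,u)=L_t(\sigma)\,L_t(u)\,\bigl(1-\tanh^2t\sigma\,\tanh^2tu\bigr). \]
All three factors are positive and decreasing in $t$, so $\partial_u^2\Phi>0$. The difference $L_{t_0}-L_1$ is positive and tends to $(1-t_0^2)/3$ at $0$. Therefore, for $|\sigma|,|u|\leq2$,
\[ \partial_u^2\Phi\geq\bigl(L_{t_0}(\sigma)-L_1(\sigma)\bigr)L_1(u)(1-\tanh^42)\geq c/u^2 . \]
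Thus the remainder of the expansion is non-negative, and in this range it is at least $c\Psi(u/\sigma)$. The same argument applies with $s$ and $\eta$ exchanged.
\end{proof}

Put $v(r)=Z(r)-Z(r-1)$ and $\beta(z)=-\log(1-z^2)\geq z^2$.

\begin{lem}\label{N}
The following hold with an absolute constant $C$ and $\cN=\cN(\gamma)$.

(a) $\|Z-Z(\cdot-\rho)\|_2^2\leq C\cN$ for $0\leq\rho\leq1$.

(b) $\int\beta(v)\,dr\leq C\cN$.

(c) $|\Delta r|\leq2\min(|\Delta s|,|\Delta\eta|)+2+C\cN$ for any two points of $\gamma$.
\end{lem}
\begin{proof}
(a) When $|\Delta r|\leq1$, both values of $\Psi$ are at least $(\Delta Z)^2/2$. With $\theta(\rho)=(1-|\rho|)_+$ this gives
\[ \cN\geq\iint\theta(\Delta r)(\Delta Z)^2\bigl(1+Z'(r_1)Z'(r_2)\bigr)dr_1dr_2 . \]
We have $(\Delta Z)^2Z'(r_1)Z'(r_2)=-\frac1{12}\partial_1\partial_2(\Delta Z)^4$. By parts, this term contributes $\frac16\int v^4\geq0$. So $\omega(\rho)=\|Z-Z(\cdot-\rho)\|_2$ satisfies $\int_0^{1/2}\omega^2\leq\cN$. The claim follows since $\omega$ is even and subadditive.

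(b) Where $|v|\leq0.99$ we have $\beta(v)\leq Cv^2$, and (a) applies. Suppose $v(r)>0.99$. Over $[r-1,r]$ the increment of $s$ is $1-v$ and that of $\eta$ is $1+v$. The pairs in $[r-1,r]^2$ with $|\Delta\eta|\geq1$ have $d\eta_1d\eta_2$-measure $v^2$. For these pairs $\Psi(\Delta s/\Delta\eta)\geq\beta(v)/2$. Hence $\beta(v(r))$ is at most $C$ times the part of $\cN$ which comes from $[r-1,r]^2$. Now integrate in $r$. The case $v<-0.99$ is symmetric.

(c) The increment $\Delta Z$ differs from $\int_{r_2}^{r_1}v$ by at most $1$, and $|v|\leq(1+v^2)/2$. Hence $|\Delta Z|\leq1+|\Delta r|/2+C\cN$.
\end{proof}

\subsection{Filling in a flat interval.}
At an endpoint of a flat interval the pull-back determines only one of the two curves. We obtain the other one by smoothing.

Let $t<1/2$. The curve $t\gamma$ is described by $Z_t(r)=tZ(r/t)$. Let $Y(r)$ be the mean of $Z_t$ over $[r-t,r]$, so that $Y'(r)=v(r/t)$. Let $\tilde\gamma$ be the curve described by
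\[ \tilde Z=\kappa*Y,\qquad \kappa(r)=\cosh^{-2}2r . \]
The kernel $\kappa$ has integral $1$ and is comparable to $e^{-4|r|}$. Its derivatives are $O(\kappa)$. Thus $|\tilde Z-Z_t|\leq C$ with an absolute constant.

Since $Y'=O(e^{-2|r|/t})$, the derivatives of $\tilde Z$ are $O(e^{-4|r|})$. So the maps of the half-line given by $t\gamma$ and $\tilde\gamma$ have the same first derivative at $0$, and their second derivatives are H\"older and vanish there. The same is true at $\infty$. Hence both pairs $(t\gamma,\tilde\gamma)$ and $(\tilde\gamma,\tilde\gamma)$ define regular maps.

\begin{prop}\label{fill}
$\cK_1(\tilde\gamma)+2\cQ_1(t\gamma,\tilde\gamma)\leq Ct\,\cN(\gamma)$, with an absolute constant $C$.
\end{prop}
\begin{proof}
Put $\epsilon=t\cN(\gamma)$, $w=\tilde Z'$ and $m=\kappa*|Y'|\geq|w|$. By Lemma~\ref{N}(b) and Jensen's inequality, the integrals of $(Y')^2$, $m^2$ and $\beta(w)$ are at most $C\epsilon$.

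We have $M_1(\Delta s)M_1(\Delta\eta)\leq16e^{-4|\Delta r|}$. Together with Lemma~\ref{N}(a) this gives
\[ \cQ_1(t\gamma,\tilde\gamma)\leq C\|Z_t-\tilde Z\|_2^2\leq C\|Z_t-Y\|_2^2+C\|Y'\|_2^2\leq C\epsilon . \]

From now on $s,\eta$ are the coordinates on $\tilde\gamma$, so $s'=1-w$ and $\eta'=1+w$. Apply Lemma~\ref{split} to the pair $(\tilde\gamma,\tilde\gamma)$ and use the definition of $\cJ$. In the notation of~\eqref{ups},
\[ \cK_1(\tilde\gamma)=\iint X\,dr_1dr_2,\qquad
X=\partial_1\Upsilon^+\partial_2\Upsilon^+-\partial_1\Upsilon^-\partial_2\Upsilon^- . \]
The minus sign appears because $x$ decreases with $r$ on the negative half-line. We may assume $\Delta r>0$, and we distinguish three ranges.

\emph{Pairs with $\Delta r\leq1$.} The functions $m$ and $1\pm w=\kappa*(1\pm Y')$ vary by bounded factors on unit intervals. Also $|w'|\leq C\min(m,1\pm w)$, whence $|w'|\leq Cm(1\pm w)$. So the first derivatives of $\log(\Delta\eta/\Delta r)$ and $\log(\Delta s/\Delta r)$ are $O(m(r_1))$. The same is true of $\psi(\Delta\eta)-\psi(\Delta s)$ for any fixed smooth $\psi$. Hence $|X|\leq Cm(r_1)^2$, and these pairs contribute at most $C\epsilon$.

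For $\Delta r>1$, let $\bar w$ be the mean of $w$ over $[r_2,r_1]$ and write
\[ X=\prod_{i=1,2}(\eta_i'\tanh\Delta\eta-s_i'\tanh\Delta s)-\prod_{i=1,2}(\eta_i'\coth\Delta\eta-s_i'\coth\Delta s). \]

\emph{Pairs with $\Delta r>1$ and $|\bar w|\leq1/2$.} Each factor equals $2w_i$ up to an error $O\bigl(e^{-\Delta r/2}(|w_i|+|\bar w|)\bigr)$. So $|X|\leq Ce^{-\Delta r/2}(w_1^2+w_2^2+\bar w^2)$, and the contribution is at most $C\epsilon$.

\emph{Pairs with $\Delta r>1$ and $|\bar w|>1/2$.} By symmetry let $\bar w>1/2$, so that $\Delta\eta\geq\max(1,\Delta s)$. The terms of $X$ containing $\eta_1'\eta_2'$ or $s_1's_2'$ are negative. Therefore
\[ X\leq C(s_1'+s_2')(\coth\Delta s-1). \]
Fix $r_1$. Since $\Delta s\geq cs_1'$, the integral in $r_2$ of the term with $s_2'$ is at most $C(1+\beta(w_1))$. The point $r_1$ lies in the set where the Hardy--Littlewood maximal function of $w$ exceeds $1/2$. This set has measure at most $C\|w\|_2^2$. So the term contributes at most $C\epsilon$, and so does the term with $s_1'$.
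\end{proof}

We now fix $\ell_0>2$ so that the constant $C$ of Proposition~\ref{fill} satisfies $C/\ell_0\leq c/2$, where $c$ is the constant of Proposition~\ref{drop} for $t_0=1/2$.

\section{Rigidity of scalings}
\subsection{Real bounds.}
Remove from $\TT$ the sets $f^{-j}(U)$, $0\leq j<q_n+q_{n+1}$. We call the remaining arcs \emph{bridges} of level $n$.

\begin{fact}\label{bounds}
For $f\in\cC_\ell\cup\cF_\ell$ the following hold, with constants independent of $n$.

(a) The largest length of a bridge tends to $0$ as $n\to\infty$.

(b) If $f\in\cF_\ell$, each removed arc is at least $c$ times as long as either adjacent bridge. If $f\in\cC_\ell$, then $|\tau_n|\leq C$, $\tau_n\tau_{n+1}\geq1+c$, and the maps $\phi_n$ are uniformly Lipschitz on $[\tau_n,0]$.

(c) Each bridge is mapped onto one of the two bridges adjacent to $U$ by an iterate of $f$. This iterate is a diffeomorphism near the closure of the bridge, and its distortion on the bridge is at most $K$.
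\end{fact}

For homeomorphisms these are standard consequences of the Herman--\'Swi\c{a}tek bounds, which hold for real $\ell$; see Section 3 of part I of~\cite{dFdM}, and~\cite{EdF}. For $\cF_\ell$, parts (a) and (b) are Proposition 2 of~\cite{GJSTV} and its corollary. Part (c) then follows from the Koebe principle~\cite{dMvS}, with the two adjacent removed arcs providing the space.

\subsection{The pull-back.}
Let $f,g$ be as in Theorem~\ref{rigid}. Objects associated with $g$ carry a hat.

\paragraph{Closing the critical orbits.}
Choose $\omega_N$ so that $f_N(x)=f(x+\omega_N)$ has the $N$-th convergent as its rotation number and $f_N^{q_N-1}(0)=a-\omega_N$. This is possible by the intermediate value theorem. The rotation number is strictly monotone in $\omega$ at irrational values, so $\omega_N\to0$. Define $g_N$ in the same way. In this subsection and in Lemma~\ref{near}, $U$ and $\xi_\pm$ refer to $f_N$.

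Call a regular map $h$ \emph{admissible} if $h(f_N^j(0))=g_N^j(0)$ for all $j$. Such maps exist, because the two cycles have the same cyclic order. All constants below are independent of $N$ and $h$. All statements are meant for large $N$, and how large may depend on auxiliary parameters.

By Fact~\ref{bounds}(a), the $f$-orbit of $0$ accumulates at $0$ from both sides, and also at every endpoint of a bridge. For each fixed $j$ we have $f_N^j(0)\to f^j(0)$ and $g_N^j(0)\to g^j(0)$. This gives the following property.

\medskip
$(*)$ \emph{Fix a one-sided neighborhood of $0$, or a neighborhood of an endpoint of a bridge. Its images under admissible maps have lengths bounded below. The same holds for the inverse maps and the bridges of $g$.}

\paragraph{Model maps.}
Fix a small $\delta_0$. Let $\theta$ be an even smooth function, non-increasing in $|x|$, equal to $1$ for $|x|\leq2\delta_0$ and to $0$ for $|x|\geq3\delta_0$. For admissible $h$ put
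\[ h^*(x)=\theta(x)h(x)+(1-\theta(x))\,\pi x/\delta_0 . \]
We have $\theta h'+(1-\theta)\leq(h^*)'\leq\theta h'+C$. So $h^*$ is a regular map of $\RR\cup\{\infty\}$, and $\cE(h^*)\leq C\cE(h)$. Let $\gamma_\pm$ be its curves and define
\[ \cL(h)=\cN(\gamma_+)+\cN(\gamma_-)+\cQ_1(\gamma_+,\gamma_-). \]

For the class $\cC_\ell$, put $h_+=h_-=p^{-1}\circ h^*\circ p$ and $\cJ^*=\cJ(h_+)$. For the class $\cF_\ell$, let $h_\pm$ be the map with the curve $t\gamma_\pm$ on the side $\pm x>0$ and the curve $\tilde\gamma_\pm$ on the other side, which we call the \emph{smoothed side}. In this case put $\cJ^*=\cJ(h_+)+\cJ(h_-)$. In both cases Lemma~\ref{split}, Propositions~\ref{drop} and~\ref{fill}, and the choice of $\ell_0$ give
\begin{equation}\label{model}
\cJ(h^*)-\cJ^*\geq c\,\cL(h).
\end{equation}

We record some uniform bounds for the smoothed side. Since $h^*$ is a fixed linear map for $|x|\geq3\delta_0$, the function $Y$ equals a fixed constant for all $r$ beyond a fixed point. Hence
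\begin{equation}\label{slope}
|\tilde Z(r)|\leq C+|r|,\qquad 1\pm\tilde Z'(r)\geq ce^{-4|r|},
\end{equation}
and the derivatives of $\tilde Z$ are uniformly $O(\min(1,e^{-4r}))$. By $(*)$ and $|\tilde Z-Z_t|\leq C$, a lower bound on one of the coordinates $s,\eta$ on any of these curves implies a lower bound on the other. So the maps $h_\pm$ and their inverses are equicontinuous at $0$. On the smoothed side, outside any neighborhood of $0$, they are uniformly bounded in $C^3$.

\paragraph{Definition of the pull-back.}
Outside $U$ put $Th=g_N^{-1}\circ h\circ f_N$. Near the endpoints of $U$ this reads
\[ Th=\hat\xi_\pm^{-1}\circ h_\pm\circ\xi_\pm . \]
If $U$ is an arc, use the same formula on two small collars of fixed size inside $U$. By the bounds above, we can extend $Th$ over the rest of $U$ with uniform $C^3$ bounds on the extension and its inverse. Then $Th$ is admissible, and $h\circ f_N=g_N\circ Th$ on the whole circle.

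\begin{prop}\label{step}
$\cJ(h)-\cJ(Th)\geq c\,\cL(h)-C\bigl(\cE(h)+\cE(Th)\bigr)$.
\end{prop}
\begin{proof}
By~\eqref{model}, it suffices to show that
\begin{equation}\label{four}
\cJ(h)-\cJ(Th)-\cJ(h^*)+\cJ^*=O\bigl(\cE(h)+\cE(Th)\bigr).
\end{equation}
Let $\chi$ be supported in $(-\delta_0,\delta_0)$ and equal to $1$ near $0$. Split $\cJ(h)$ by the partition of unity $\chi,\,1-\chi$. Split $\cJ(h^*)$ by a partition $\chi,\chi_+,\chi_-,\chi_\infty$, where $\chi_\pm$ has compact support in $\{0<\pm x<\infty\}$ and $\chi_\infty$ is supported in $\{|x|>3\delta_0\}$.

Split $\cJ(Th)$ and $\cJ(h_\pm)$ by the pull-backs of these functions under $f_N$ and $p$. If $U$ is an arc, continue the pull-backs of $\chi$ into the collars by cut-off functions which correspond under $\xi_\pm$. The rest of $U$, or of the smoothed side, then carries one more piece.

By Lemma~\ref{local}(a), the following pieces cancel in~\eqref{four} up to the stated error:
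\begin{itemize}
\item the pieces $\chi$ of $h$ and of $h^*$, where the two maps coincide;
\item the corresponding pieces of $Th$ and of $h_\pm$, which are related by $\xi_\pm$ and $\hat\xi_\pm$;
\item the piece $1-\chi$ of $h$ and the corresponding piece of $Th$, which are related by $f_N$ and $g_N$;
\item the pieces $\chi_\pm$ of $h^*$ and the corresponding pieces of $h_\pm$, which are related by $p$.
\end{itemize}
In the last two cases $(*)$ keeps the images of the arcs away from $0$. So all these changes of coordinates extend to circle diffeomorphisms with uniform $C^3$ bounds. The remaining pieces are bounded by Lemma~\ref{local}(b).
\end{proof}

\subsection{Bounds for the error terms.}
Let $U_\delta$ denote the $\delta$-neighborhood of $U$.

\begin{lem}\label{near}
For small $\delta$ we have $\Lambda_{U_\delta}(Th)\leq C\delta^2\cL(h)+C_\delta$, where $C$ does not depend on $\delta$. The same holds for $(Th)^{-1}$ on $\hat U_\delta$.
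\end{lem}
\begin{proof}
If the two points do not both lie within $2\delta$ of one endpoint of $U$, then $|\Delta y|\geq c_\delta|\Delta x|$, by the bounds inside $U$. So, after changing $\delta$ by a constant factor, it is enough to estimate the integral of $\log(1/|\Delta y|)$ over $|x_1|,|x_2|\leq\delta$ for $y=h_\pm(x)$.

By $(*)$, the points with $|x|=\delta$ have $|r|\leq C_\delta$. Apply Lemma~\ref{N}(c) and $|\tilde Z-Z_t|\leq C$. On both sides of $0$ we get, for $|x|\leq\delta$,
\[ |r|+\log\frac1{|y|}\leq\Xi(x):=C_\delta+C\log\frac1{|x|}+C\cL(h). \]
This settles the pairs on opposite sides of $0$, for which $|\Delta y|\geq|y_1|$. On the smoothed side~\eqref{slope} gives
\[ h_\pm'(x)=\frac yx\cdot\frac{1+\tilde Z'}{1-\tilde Z'}\geq e^{-C\Xi(x)}, \]
which settles the pairs on that side.

For the remaining pairs use the coordinates of $\gamma_\pm$, so that $|x|=e^{2ts}$ and $|y|=e^{2t\eta}$. Let $s_1>s_2$. Then $|\Delta y|\geq c|y_1|\min(1,\Delta\eta)$, and it remains to integrate $\log^+(1/\Delta\eta)$. If $\Delta s\leq1$, then
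\[ \log^+\frac1{\Delta\eta}\leq\log\frac1{\Delta s}+1+\Psi\Bigl(\frac{\Delta\eta}{\Delta s}\Bigr)\mathbf 1_{\{\Delta\eta\leq\Delta s\}} . \]
Since $dx_1dx_2\leq C\delta^2ds_1ds_2$, these pairs contribute at most $C+C\delta^2\cN(\gamma_\pm)$. If $\Delta s>1$, then by monotonicity $\log^+(1/\Delta\eta)$ is at most its mean over the pairs with the same $s_1$ and $\Delta s\leq1$. This gives the same bound.

The properties used are symmetric in $s$ and $\eta$, so the proof applies to the inverse map as well.
\end{proof}

\begin{lem}\label{absorb}
For every $\epsilon>0$ there are $C_\epsilon$ and $k_0$ such that, for large $N$, every admissible $h$ and every $m$,
\[ \sum_{k=k_0}^m\cE(T^kh)\leq\epsilon\sum_{k=0}^{m-1}\cL(T^kh)+C_\epsilon m . \]
\end{lem}
\begin{proof}
Suppose $f_N^j$ maps an arc $A$ diffeomorphically into $U_\delta$, with derivative at least $D$. We have $T^{k-j}h\circ f_N^j=g_N^j\circ T^kh$, and $g_N^j$ is Lipschitz. A change of variables and Lemma~\ref{near} give, for $k>j$,
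\begin{equation}\label{transport}
\Lambda_A(T^kh)\leq D^{-2}\Lambda_{U_\delta}(T^{k-j}h)+C_j
\leq C(\delta/D)^2\cL(T^{k-j-1}h)+C_{j,\delta,D}.
\end{equation}

Fix a level $n$ for $f$. Cover the circle by the $2\rho$-neighborhoods of the bridges and, if $f\in\cF_\ell$, of the removed arcs. Consider a bridge $B$, and let $B'$ be its image in Fact~\ref{bounds}(c). For small $\rho$ and large $N$ we can take $\delta=2|B'|$ and $D=|B'|/(2K|B|)$, so that $\delta/D=4K|B|$. By Fact~\ref{bounds}(a), the sum of $(\delta/D)^2$ over the bridges is as small as we wish if $n$ is large. Once $n$ is fixed, $D$ is bounded below on the removed arcs, and for them $\delta$ can be made as small as we wish by decreasing $\rho$. So we may assume that the coefficients of $\cL$ in~\eqref{transport} add up to at most $\epsilon/2$.

An arc which lies in no member of the cover contains the $\rho$-neighborhood of an endpoint of a bridge. By $(*)$, the pairs which do not lie in a common member of the cover therefore make a bounded contribution to $\Lambda(T^kh)$. Now sum~\eqref{transport} over the cover and over $k$. Treat $\Lambda((T^kh)^{-1})$ in the same way, with $f$ and $g$ exchanged.
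\end{proof}

\paragraph{Proof of Theorem~\ref{rigid}.}
Fix a small $\epsilon$, a large $N$ and an admissible $h$. Sum Proposition~\ref{step} along the orbit of $h$ under $T$, and use $\cJ\geq0$ and Lemma~\ref{absorb}. We get
\[ \frac c2\sum_{k<m}\cL(T^kh)\leq\cJ(h)+C\sum_{k<k_0}\cE(T^kh)+Cm . \]
Divide by $m$ and let $m\to\infty$. It follows that for every large $N$ there is an admissible map with $\cL\leq C$, where $C$ does not depend on $N$.

The corresponding functions $Z_\pm$ are $1$-Lipschitz and equal to a fixed constant for large $r$. Along a subsequence of $N$ they converge almost uniformly. We keep the notation $Z_\pm$ and $S$ for the limits. The points $(x,H(x))$ with small $x\neq0$ lie on the limit curves.

By Lemma~\ref{N}(a) and Fatou's lemma, the Lipschitz functions $Z_\pm-Z_\pm(\cdot-\rho)$ are in $L^2$. Therefore
\begin{equation}\label{slow}
Z_\pm(r)-Z_\pm(r-\rho)\to0\quad\mbox{as }r\to-\infty,
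\end{equation}
uniformly in $0\leq\rho\leq1$.

Since $0<\hat M_1\leq2$, before the passage to the limit we have $\|(M_1\otimes M_1)*S\|_2^2\leq4\cQ_1$. So in the limit the Lipschitz function $(M_1\otimes M_1)*S$ is in $L^2$, and it tends to $0$ at infinity. Suppose that $Z_+(r_i)-Z_-(r_i)$ tends to a non-zero limit, possibly infinite, for some $r_i\to-\infty$. Translate the point of $\gamma_-$ with parameter $r_i$ to the origin. By~\eqref{slow}, the translates of $S$ converge, up to sign, to the indicator of a strip or a half-plane. Its convolution with a positive kernel does not vanish, which is a contradiction. Hence $Z_+-Z_-\to0$ at $-\infty$.

Recall that $4Z=\log(y/x)$. Together with~\eqref{slow}, we obtain
\[ \log\frac{H(x')/H(x)}{x'/x}=o\bigl(1+\bigl|\log|x'/x|\bigr|\bigr)\qquad\mbox{as }x,x'\to0 . \]
This implies the theorem. \qed

\paragraph{Proof of Corollary~\ref{univ}.}
Here the orbit of $0$ is dense and $H$ extends to the topological conjugacy. By Theorem~\ref{rigid}, the maps $H_n(x)=H(d_nx)/H(d_n)$ tend to the identity almost uniformly on $\RR$. They send $\tau_n(f)$ to $\tau_n(g)$ and conjugate $\phi_n^f$ to $\phi_n^g$. The claim follows from Fact~\ref{bounds}(b). \qed

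\section{Fibonacci maps}
\subsection{Bounds.}
Let $f$ belong to one of our classes and have the golden mean rotation number. Then
\[ F_{n+1}=F_n\circ F_{n-1}=F_{n-1}\circ F_n . \]
The following facts can be read off the order of the orbits of the rotation. The maximal interval around $0$ on which $f^{q_n-1}$ is a diffeomorphism lies between $d_{n-3}$ and $d_{n-2}$. It contains $d_{n-1}$ and $d_n$, and its first $q_n$ images have bounded multiplicity of intersection. Its image under $f^{q_n-1}$ is a neighborhood of $U$, and its image under $F_n$ is the interval between $d_{n-1}$ and $d_{n-2}$.

So the inverse of $\phi_n$ equals $V_n^+\circ p^{-1}$ on $(0,\tau_n\tau_{n-1})$ and $V_n^-\circ p^{-1}$ on $(\tau_n,0)$. Here $V_n^+,V_n^-$ are the rescaled inverses of the two maps $\xi_\pm\circ f^{q_n-1}$, taken in the appropriate order. For $f\in\cC_\ell$, they coincide on $D_n=p^{-1}\bigl((\tau_n,\tau_n\tau_{n-1})\bigr)$. For $f\in\cF_\ell$ and large $n$, each of them extends past $0$ to any fixed distance, and the range of $V_n^-$ lies to the left of the range of $V_n^+$. We have
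\begin{equation}\label{values}
V_n^+(1)=0,\qquad V_n^+(z_n)=1/\tau_{n+1},\qquad\mbox{where } z_n=(\tau_{n+1}\tau_{n+2})^{-1/\ell}.
\end{equation}

The next lemma is a form of the bounded geometry of~\cite{GJSTV}.

\begin{lem}\label{geom}
For large $n$, $\tau_n\tau_{n+1}\geq1+c$ and $|\tau_n|\leq C$.
\end{lem}
\begin{proof}
By Fact~\ref{bounds}(b) we may assume $f\in\cF_\ell$. The arc $f^{-q_{n-1}}(U)$ lies between $f^{q_n}(U)$ and $f^{q_{n-2}}(U)$. The bridge which joins it to $U$ contains $f^{q_n}(U)$. So Fact~\ref{bounds}(b) gives the first inequality.

By the Koebe principle, $V_n^+$ then has bounded distortion on $[0,1]$. From~\eqref{values} we get $F_n'(0)\asymp|\tau_{n+1}|$ and $F_n'(d_{n+1})\asymp z_n^{\ell-1}|\tau_{n+1}|$, where $\asymp$ means equality up to a bounded factor. The chain rule $F_{n+2}'(0)=F_n'(d_{n+1})F_{n+1}'(0)$ becomes
\[ \log|\tau_{n+3}|=\ell^{-1}\bigl(\log|\tau_{n+1}|+\log|\tau_{n+2}|\bigr)+O(1). \]
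Since $\ell>2$, the sequence $\log|\tau_n|$ is bounded.
\end{proof}

Call an increasing map of an interval $D$ a \emph{Pick map} if it extends to a univalent map of $(\mathbb C\setminus\RR)\cup D$ which preserves each half-plane. Pick maps have non-negative Schwarzian derivative. They do not expand the Poincar\'e metrics of intervals, and they map Poincar\'e neighborhoods into Poincar\'e neighborhoods with the same angle. A family of Pick maps which is bounded on $D$ is normal. The next lemma uses Sullivan's argument for convergence to the Epstein class; see~\cite{dMvS}.

\begin{lem}\label{pick}
Every sequence of $n$ has a subsequence along which $D_n$ converges and $V_n^\pm$ converge almost uniformly to Pick maps $V^\pm$.
\end{lem}
\begin{proof}
Up to rescaling, $V_n^\pm|D_n$ is a composition of maps of two kinds. The first kind are restrictions of $p^{-1}$ to intervals avoiding $0$, and these are Pick maps. The second kind are diffeomorphisms with bounded Schwarzian derivative, defined on intervals $J_i$ of bounded total length.

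The largest $|J_i|$ tends to $0$. Indeed, any fixed number of the first intervals are pull-backs of a shrinking interval, and the later ones lie in bridges of high level. Replace each factor of the second kind by a M\"obius map with the same domain and range. This can be done with an error $O(|J_i|^2)$ in the Poincar\'e metric of the range. Pick maps do not increase these errors, so the total error is $O(\sum|J_i|^2)=o(1)$. The ranges of $V_n^\pm$ are bounded by Lemma~\ref{geom}. Hence subsequential limits exist, and they are Pick maps or constants.

The limit $V^+$ is not constant by~\eqref{values}. We may assume that $V^+_{n\pm1}$ also converge. Near $d_{n-1}$ we have $F_n=F_{n+1}\circ F_{n-1}^{-1}$. So near $\lim\tau_n$ the maps $\phi_n$ converge to a local diffeomorphism. Its value at that point is $\lim1/\tau_{n+1}$, which lies in $(\lim\tau_n,0)$. Hence $V^-$ is not constant.
\end{proof}

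\subsection{Fixed points.}
\paragraph{Proof of Theorem~\ref{fixed}.}
We use the standard gluing construction. Identify the ends of the interval between $0$ and $d_n$ by the local diffeomorphism $F_n$. This gives a $C^3$ circle, which we orient from $0$ to $d_n$ and identify with $\TT$ by a map that is linear near $0$. The map $F_{n+1}$ commutes with $F_n$, so it induces a map $f_{(n)}$ of this circle. The map $f_{(n)}$ is in the same class as $f$, and its rotation number does not depend on $n$. For large $k$ and any $i\geq1$, its orbit of $0$ visits $d_{n+k}$ and $F_{n+k}(d_{n+k+i})$ at times which depend only on $k$ and $i$.

Apply Theorem~\ref{rigid} to two consecutive maps of this sequence. It shows that, as $n\to\infty$,
\[ \tau_{n+1}-\tau_n\to0,\qquad
\phi_{n+1}(d_{n+1+i}/d_{n+1})-\phi_n(d_{n+i}/d_n)\to0 . \]
Take a subsequence of $n$ along which $\tau_{n+k}$ and $V^\pm_{n+k}$ converge for each fixed $k$. All $\tau_{n+k}$ have the same limit $\tau_*<-1$. The limits of $\phi_{n+k}$ are analytic near $0$ and agree at the points $\tau_*^{-i}$, so the limits of $V^+_{n+k}$ coincide. By the last paragraph of the proof of Lemma~\ref{pick}, so do the limits of $V^-_{n+k}$.

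Thus all $\phi_{n+k}$ converge to one map $\phi_*$, almost uniformly on the interval $(\inf V^-,\sup V^+)$. Also $x_{n+k}\to x_*:=V^+(0)$. We have $\phi_*(\tau_*)=1/\tau_*$ and $\phi_*(1/\tau_*)=\tau_*^{-2}$, so
\begin{equation}\label{xstar}
\tau_*<x_*<1/\tau_* .
\end{equation}
The relation $F_n=F_{n-2}\circ F_{n-1}$ shows that on $[0,\tau_*x_*)$ the maps $\phi_n$ converge to the right-hand side of~\eqref{fix}. That function increases from $1$ to $\tau_*^2$. Therefore $\sup V^+=\tau_*x_*>1$. By analytic continuation, \eqref{fix} holds on $[x_*,\tau_*x_*)$.

It remains to show that the limit is unique. Glue the ends of $[0,1]$ by $\phi_*$ and consider the circle map induced by $\tau_*^{-1}\phi_*(\tau_*x)$. It is in the same class as $f$, since $V^+=V^-$ for $\cC_\ell$ and $V^-(0)<V^+(0)$ for $\cF_\ell$. It is a limit of the maps $f_{(n)}$, so it has their rotation number. Its orbit of $0$ visits $\tau_*^{-k}$ and $\tau_*^{-k}\phi_*(\tau_*^{-i})$ at the times mentioned above.

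Apply Theorem~\ref{rigid} to two such circle maps, obtained from any two maps of the class and any subsequences. Letting $k\to\infty$, we see that they have the same $\tau_*$ and the same values $\phi_*(\tau_*^{-i})$. By analyticity they have the same $V^+$, and hence the same $x_*$ and $\phi_*$. \qed

\subsection{Limit maps.}
We now vary the class and let $\ell\to\infty$. Write $V=V^+$ and $\alpha=|\tau_*|^{1/\ell}$, and let $G_*$ be the map $G$ associated with $\phi_*$. It is analytic on $(\tau_*^2x_*,\tau_*x_*)$. Equation~\eqref{fix} says that
\begin{equation}\label{linear}
G_*(V(z))=V(z/\alpha^2),\qquad 0\leq z<\alpha^2 .
\end{equation}
In particular $G_*(x_*)=x_*$ and $G_*'(x_*)=\alpha^{-2}$.

\begin{lem}\label{tau}
For $\ell\geq3$, the numbers $\tau_*$ lie in a compact subset of $(-\infty,-1)$.
\end{lem}
\begin{proof}
We use the cross-ratio estimate of~\cite{LS}, Lemma 2.3. We have $V(1)=0$, $V(\alpha^{-2})=1/\tau_*$ and $\phi_*'(0)V'(1)=\ell$. Differentiating~\eqref{linear} at $z=1$ gives $V'(\alpha^{-2})=\ell\alpha^2\tau_*^{-2}$.

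Since $V$ is a Pick map on $(0,\alpha^2)$, we have $V''/V'\leq2/(\alpha^2-z)$. Integrating this twice over $[\alpha^{-2},1]$ gives
\[ |\tau_*|^{-1}\leq V'(\alpha^{-2})\,\alpha^{-2}(\alpha^2-\alpha^{-2}). \]
With $\lambda=\log|\tau_*|$ this reads
\[ e^\lambda\leq2\ell\sinh(2\lambda/\ell)\leq6\sinh(2\lambda/3). \]
The inequality fails both for small and for large $\lambda$.
\end{proof}

\paragraph{Construction of a limit.}
Take any sequence of classes with $\ell\to\infty$. By Lemma~\ref{tau} and~\eqref{xstar}, we may assume that $\tau_*\to\tau=-e^\lambda$ and $x_*\to\bar x\in[\tau,1/\tau]$. We may also assume that the Pick maps $V(1+w/\ell)$ converge to a map $P$ on $(-\infty,2\lambda)$. Since $P(0)=0$ and $P(-2\lambda)=1/\tau$, the limit is a Pick map.

Put $x_0=P(-\infty)<1/\tau$ and $\phi=\exp\circ P^{-1}$. Then $\phi_*\to\phi$ uniformly on a complex neighborhood of each compact subinterval of the range of $P$. As in the proof of Theorem~\ref{fixed}, equation~\eqref{fix} shows that this range is $(x_0,\tau x_0)$, and the equation holds there for $\phi$.

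The map $G$ is analytic on $J=(\tau^2x_0,\tau x_0)$, which contains $[\tau,0]$. Its Schwarzian derivative is strictly negative, because that of $\exp$ is. We have $G(P(w))=P(w-2\lambda)$, so $G(x_0)=x_0$. From~\eqref{linear} we also get $G(\bar x)=\bar x$ and $G'(\bar x)=1$.

\begin{lem}\label{member}
The triple $(\phi,x_0,\tau)$ satisfies the conditions of Fact~\ref{ewf}, and $\bar x=x_0$.
\end{lem}
\begin{proof}
Let $\Gamma(x)=\tau\phi(x/\tau^2)$. This map is decreasing, $\Gamma^2=G$ on $J$ by~\eqref{fix}, and $\Gamma(\bar x)\in(\tau,0)$. The function $(G')^{-1/2}$ is strictly convex, so $G'=1$ at no more than two points.

Suppose $\Gamma(\bar x)\neq\bar x$. Then both of these points are fixed by $G$ with multiplier $1$. The mean value theorem gives a third point with $G'=1$, which is impossible. So $\Gamma(\bar x)=\bar x$ and $\Gamma'(\bar x)=-1$. It follows that $G''(\bar x)=0$, and then $G'''(\bar x)<0$ by the sign of the Schwarzian derivative. By convexity, $G'<1$ at all other points. Hence $\bar x$ is the only fixed point of $G$, and $\bar x=x_0$. This proves condition 4.

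The identities $G(x_0)=\Gamma(x_0)=x_0$ give $\phi(x_0/\tau)=\tau x_0$ and $\phi(x_0/\tau^2)=x_0/\tau$. The second one implies $x_0/\tau<\phi(0)=1$. So condition 1 holds with any $R\in(\tau x_0,\tau^2)$.

The circle map in condition 2 is a limit of rescaled first return maps of golden mean maps. So it has the required rotation number, by continuity.

For condition 3, take the disk $P(\{\mathrm{Re}\,w<\log R\})$. The half-plane $\{\mathrm{Re}\,w<\log r\}$ is the Poincar\'e neighborhood of $(-\infty,\log r)$ with angle $\pi/2$. So $P$ maps it into the disk with diameter $(x_0,\phi^{-1}(r))$. Finally, $\phi^{-1}=P\circ\log$ is a Pick map.
\end{proof}

\paragraph{Proof of Theorem~\ref{main}.}
By Lemma~\ref{member} and Fact~\ref{ewf}, all the subsequential limits constructed above coincide. Hence $(\phi_*,x_*,\tau_*)\to(\phi,x_0,\tau)$ as the real number $\ell$ tends to $\infty$, both for $\cC_\ell$ and for $\cF_\ell$.

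For $\ell\geq\ell_0$, use Theorem~\ref{fixed} to choose $k_\ell$ as follows. For all $n\geq k_\ell-1$, the numbers $\tau_n$ and $x_n$ of $f_\ell$ should be within $1/\ell$ of their limits, and $\phi_n$ should be within $1/\ell$ of $\phi_*$ on $[x_*,1]$.

The map $\phi$ sends $(x_0,x_0/\tau)$ onto $(0,\tau x_0)$, and $\tau\phi(x/\tau)$ sends $(x_0/\tau,\tau x_0)$ onto $(x_0,0)$. So, for large $\ell$, on compact subsets of these two intervals $\cR^{n_\ell}(f_\ell)$ is given by its first and second branch, respectively. These branches converge to $\phi(x)$ and $\tau\phi(x/\tau)$. \qed

\end{document}
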